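# Donaldson's iteration converges to the Calabi flow for all time

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 2005 Donaldson predicted that his iteration $T_k=\mathrm{Hilb}_k\circ\mathrm{FS}_k$ for balanced metrics is a discrete approximation to the Calabi flow. We prove this on every polarized manifold, with time step $1/(2k^2)$. The convergence is smooth while the flow is smooth. For all times and all initial data in $\mathcal E^2$, the iteration and the balancing flow converge to the weak Calabi flow in the Mabuchi metric. The main step is that the balancing energies Mosco converge to the K-energy.

## 1. Introduction

Let $X$ be a connected compact complex $n$-manifold and $(L,h)$ a Hermitian line bundle with Kähler curvature form $\omega\in c_1(L)$. Put $dd^c=\frac{i}{2\pi}\partial\bar\partial$ and
$$\mathcal H=\{\psi\in C^\infty(X):\omega_\psi:=\omega+dd^c\psi>0\},\qquad \mathrm{MA}(\psi)=\omega_\psi^n\Big/\int_X\omega^n .$$
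Write $\operatorname{tr}_\psi$ for the trace with respect to $\omega_\psi$, and $\Delta_\psi=\operatorname{tr}_\psi dd^c$. The scalar curvature is $S(\psi)=\operatorname{tr}_\psi\operatorname{Ric}\omega_\psi$, where $\operatorname{Ric}\omega_\psi\in c_1(X)$, and $\bar S$ is its mean.

The Calabi flow $\dot\phi=S(\phi)-\bar S$ is the gradient flow of the K-energy $M$. The completion $(\mathcal E^2,d)$ of $\mathcal H$ in the Mabuchi metric is a Hadamard space, on which $M$ is convex and lower semicontinuous. The resulting semigroup $\mathsf C_t$ is the *weak Calabi flow*. It exists for all time and agrees with the smooth flow while the latter exists [St, BDL].

For large $k$, let $\mathcal B_k$ be the space of Hermitian inner products on $H^0(X,L^k)$, and let $N=\dim H^0(X,L^k)$. Set
$$\mathrm{Hilb}_k(\psi)(s,s)=\int |s|^2_{h^k}e^{-k\psi}\,\mathrm{MA}(\psi),\qquad 
\mathrm{FS}_k(H)=\frac1k\log\Big(\frac1N\sum_i|s_i|^2_{h^k}\Big),$$
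where $(s_i)$ is $H$-orthonormal. Donaldson's map is $T_k=\mathrm{Hilb}_k\circ\mathrm{FS}_k$, and its fixed points are the balanced metrics. The *balancing flow* $\mathsf C^k_t$ is the flow of $\dot H=2k^2(T_kH-H)$. Put $\delta_k=1/(2k^2)$ and $O_k=\mathrm{Hilb}_k(0)$.

### The problem and previous results

Donaldson [D2, §1] wrote of $T_k$ and its variants: "It seems likely that these maps, which are dynamical systems on finite-dimensional spaces, can be viewed as discrete approximations to the Ricci and Calabi flows."

* Berman [Be] proved the Ricci flow part, which concerns the variants. Takahashi [T] improved it to smooth convergence.
* Fine [F] proved that the continuous balancing flow converges to the Calabi flow *as long as the latter stays smooth*. This restriction matters, since a finite-time singularity on $\mathbb{CP}^{10}$ has been announced in [O].
* Chen–Sun, Berndtsson and Darvas–Lu–Rubinstein quantized the metric space $\mathcal E^2$; see [DLR].
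* Hisamoto [H], Li–Wang [LW] and K. Zhang [Z] recently identified the infimum of the Calabi functional with that of the metric slope of $M$.

To my knowledge, convergence of $T_k$ to the Calabi flow was not known even for short time. Nor was convergence of the balancing flow known beyond the smooth existence time.

### Results

Give $\mathcal B_k$ the symmetric-space distance $d_k(H,H')^2=\frac1{k^2N}\sum(\log x_i)^2$, where the $x_i$ are the eigenvalues of $H'$ relative to $H$. For $H_k\in\mathcal B_k$ and $u\in\mathcal E^2$, write $H_k\to u$ if
$$d_k(H_k,\mathrm{Hilb}_k\psi)\to d(u,\psi)\quad\text{for all }\psi\in\mathcal H .$$
Say that $(H_k)$ *quantizes* $u$ if in addition $d(\mathrm{FS}_kH_k,u)\to0$. The sequence $\mathrm{Hilb}_ku$ quantizes $u\in\mathcal H$. By [DLR, Theorem 1.2], the inner products $\int|s|^2_{h^k}e^{-ku}\,\mathrm{MA}(0)$ quantize any $u\in\mathcal E^2$.

**Theorem A.** *Let $(H_k)$ quantize $u\in\mathcal E^2$. Suppose that $m_k\delta_k\to t$ and $t_k\to t$, where $t\in[0,\infty)$. Then both $T_k^{m_k}H_k$ and $\mathsf C^k_{t_k}H_k$ quantize $\mathsf C_tu$. In particular,*
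$$d\big(\mathrm{FS}_k(T_k^{\lfloor 2k^2t\rfloor}H_k),\ \mathsf C_tu\big)\to0$$
*locally uniformly in $t\in[0,\infty)$.*

**Theorem B.** *Let $(\phi_t)_{0\le t\le t_0}$ be a smooth Calabi flow. For every $r$ there is $C$ such that, for all large $k$ and all $m$ with $m\delta_k\le t_0$,*
$$\|\mathrm{FS}_k(T_k^m\,\mathrm{Hilb}_k\phi_0)-\phi_{m\delta_k}\|_{C^r}\le C/k .$$

Neither theorem assumes stability or any condition on automorphisms.

Let $E$ be the Monge–Ampère energy, defined by $dE_\psi=\mathrm{MA}(\psi)$ and $E(0)=0$. The *balancing energy* is
$$Z_k(H)=2k\big(E(\mathrm{FS}_kH)-E(\mathrm{FS}_kO_k)\big)+\frac2N\log\det(O_k^{-1}H).$$
Following [KS, Ba], a sequence with $d_k(H_k,O_k)$ bounded converges *weakly* to $u$ if the following holds: whenever $P_k\to u$ and $Q_k\to w$, the projections of $H_k$ onto the geodesic segments $[P_k,Q_k]$ converge to $u$. Convergence implies weak convergence.

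**Theorem C.** *The functionals $Z_k$ Mosco converge to $M$. That is:*

1. *If $H_k\to u$ weakly, then $\liminf Z_k(H_k)\ge M(u)$.*
2. *Every $u\in\mathcal E^2$ admits $H_k\to u$ with $Z_k(H_k)\to M(u)$.*

Donaldson [D1] showed that a $C^\infty$ limit of balanced metrics has constant scalar curvature. For existence, a $C^0$ bound on the potentials is enough.

**Corollary D.** *If balanced metrics $B_k$ exist for infinitely many $k$, with $\operatorname{osc}\mathrm{FS}_kB_k$ bounded, then $c_1(L)$ contains a Kähler metric of constant scalar curvature.*

### Method

We use the idea of Bačák [Ba]. On varying Hadamard spaces, convergence of resolvents yields convergence of gradient flows, through slope estimates that need no regularity of the limit flow. Here we prove convergence of resolvents directly (§§3–4), using the fact that resolvents of $M$ at smooth points are classical potentials.

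Donaldson's map is an explicit Euler scheme, so Bačák's theorem does not apply to it. We treat it by a discrete evolution variational inequality that comes from trace concavity (§6).

## 2. Background

### Mabuchi geometry

We use the following facts from [Ch, Da]. For $\psi,\phi\in\mathcal H$, the $d$-geodesic $(\gamma_s)_{0\le s\le1}$ from $\psi$ to $\phi$ is the largest subgeodesic with boundary values at most $\psi$ and $\phi$. It is $C^1$ on $X\times[0,1]$. Its Lipschitz constant in the $X$ variable is bounded in terms of $\|\psi\|_{C^2}$ and $\|\phi\|_{C^2}$ [DR]. The initial velocity $v=v(\psi,\phi)$ satisfies
$$\inf(\phi-\psi)\le v\le\phi-\psi,\qquad \int v\,\mathrm{MA}(\psi)=E(\phi)-E(\psi),\qquad \int|v|^p\,\mathrm{MA}(\psi)=d_p(\psi,\phi)^p \tag{1}$$
for $p=1,2$, where $d_2=d$.

We have $d_1(u,w)\le d(u,w)\le\|u-w\|_\infty$ and $|\sup u|\le C(1+d_1(u,0))$. Convergence in $d_1$ implies convergence in $L^1$. Every $u\in\mathcal E^2$ is the $d$-limit of a sequence in $\mathcal H$ decreasing to $u$.

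### The K-energy

For a closed real $(1,1)$-form $\chi$, let $\bar\chi$ be the mean of $\operatorname{tr}_\psi\chi$. Define $\mathcal J_\chi$ by $d\mathcal J_\chi=(\operatorname{tr}_\psi\chi-\bar\chi)\mathrm{MA}(\psi)$ and $\mathcal J_\chi(0)=0$. With $F=\log(\omega_\psi^n/\omega^n)$,
$$M=\mathrm{Ent}-\mathcal J_{\operatorname{Ric}\omega},\qquad \mathrm{Ent}(\psi)=\int F\,\mathrm{MA}(\psi)\ge0 .$$
One has $|\mathcal J_\chi(\psi)|\le C_\chi(1+d_1(\psi,0))$ and $\mathcal J_\omega\ge0$. If $E(\psi)=0$, then $0\le\sup\psi\le C(1+\mathcal J_\omega(\psi))$.

For $\chi\ge0$, convexity [BB] gives
$$(M+\mathcal J_\chi)(\phi)-(M+\mathcal J_\chi)(\psi)\ge\int v(\psi,\phi)\,\big(\bar S-S(\psi)+\operatorname{tr}_\psi\chi-\bar\chi\big)\mathrm{MA}(\psi). \tag{2}$$
The space $\mathcal H$ is *dense in energy*: for $p=1,2$, each $u\in\mathcal E^p$ is a $d_p$-limit of $\psi_j\in\mathcal H$ with $M(\psi_j)\to M(u)$ [BDL]. Together with (2), this shows that the metric slope $|\partial M|$ is finite on $\mathcal H$.

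**Chen–Cheng estimates** [CC]. Suppose $\psi\in\mathcal H$, $\sup\psi=0$ and $\Delta_\psi F=\operatorname{tr}_\psi\eta-f$. Then for $p<\infty$,
$$\omega_\psi\ge C^{-1}\omega,\qquad\|\psi\|_{W^{4,p}}\le C,$$
where $C$ depends only on $(X,\omega)$, $p$, and bounds for $\mathrm{Ent}(\psi)$, $\|\eta\|_\infty$ and $\|f\|_\infty$. We apply this when $\sup F$ is already bounded, so for $n=1$ it is linear elliptic theory.

### Gradient flows

Let $f$ be convex and lower semicontinuous, with dense domain in a Hadamard space. Its resolvent $J_\lambda x=\operatorname{argmin}\,(f+d(\cdot,x)^2/2\lambda)$ and its flow $\mathsf C_t$ are nonexpansive, and $J_\lambda x\to x$ as $\lambda\to0$. The flow decreases $f$, and $t\mapsto\mathsf C_tx$ is $|\partial f|(x)$-Lipschitz. Moreover [AGS, Ba],
$$d(J_\lambda x,y)^2-d(x,y)^2\le2\lambda\big(f(y)-f(J_\lambda x)\big),\tag{3}$$
$$d(\mathsf C_tx,y)^2-d(x,y)^2\le2t\big(f(y)-f(\mathsf C_tx)\big),\tag{4}$$
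$$d\big(\mathsf C_tx,(J_{t/m})^mx\big)\le\frac{t}{\sqrt2\,m}|\partial f|(x).\tag{5}$$
Below, $J_\lambda$ and $J^k_\lambda$ denote the resolvents of $M$ and $Z_k$.

### Quantization

We often omit the index $k$. Identify tangent vectors at $H\in\mathcal B_k$ with $H$-selfadjoint endomorphisms $a$, so that
$$\exp_Ha=H(e^{-ka}\cdot,\cdot),\qquad\langle a,b\rangle=N^{-1}\operatorname{tr}(ab).$$
Write $|a|$ for this norm and $\|a\|$ for the operator norm. Define $\mu=\mu_H$ by $TH=H(\mu\,\cdot,\cdot)$.

Let $(s_i)$ be an $H$-orthonormal eigenbasis of $a$, with eigenvalues $a_i$, and put $p_i=|s_i|^2/\sum_l|s_l|^2$. Then
$$d\mathrm{FS}_H(a)=f_a:=\sum a_ip_i,\qquad \mu_{ii}=N\int p_i\,\mathrm{MA}(\mathrm{FS}\,H).$$
Hence $\operatorname{tr}\mu=N$ and $\nabla Z_k(H)=2k(\mu-1)$. The function $Z_k$ is geodesically convex (see [D1, F]), and $\mathsf C_t^k$ is its gradient flow.

The Tian–Catlin–Zelditch–Lu expansion (see [F, §1]) reads
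$$\rho_k(\psi):=e^{k(\mathrm{FS}\,\mathrm{Hilb}\,\psi-\psi)}\sim1+\frac{S(\psi)-\bar S}{2k}+\cdots. \tag{6}$$
It holds to all orders in every $C^r$, uniformly on $C^\infty$-compact subsets of $\mathcal H$. Its coefficients are polynomials in the curvature and its derivatives. Note that $\int\rho_k(\psi)\,\mathrm{MA}(\psi)=1$.

Let $\mathrm{Op}(f)$ be the Toeplitz operator of $f$ for $\mathrm{Hilb}\,\psi$, that is, multiplication by $f$ followed by the orthogonal projection $\Pi$ onto holomorphic sections. Hörmander's estimate for $(1-\Pi)(fs)$ gives, with the same uniformity,
$$\|\mathrm{Op}(f)\|\le\|f\|_\infty,\qquad0\le\mathrm{Op}(f^2)-\mathrm{Op}(f)^2\le C\|df\|_\infty^2/k. \tag{7}$$
Taking traces and polarizing, we get $\langle\mathrm{Op}f,\mathrm{Op}\,g\rangle\to\int fg\,\mathrm{MA}(\psi)$.

By (6), the weight defining $T\,\mathrm{Hilb}\,\psi$ is $\rho_k^{-1}(1+O(k^{-2}))$ times the weight defining $\mathrm{Hilb}\,\psi$. Therefore
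$$\|\nabla Z_k(\mathrm{Hilb}\,\psi)-\mathrm{Op}(\bar S-S(\psi))\|=O(1/k). \tag{8}$$
Also $d\mathrm{Hilb}_\psi(f)=\mathrm{Op}(f-k^{-1}\Delta_\psi f)$. Integrating (8) along $s\mapsto s\psi$ gives the first statement below, and convexity at $O_k$ gives the second:
$$Z_k(\mathrm{Hilb}\,\psi)\to M(\psi),\qquad Z_k(H)\ge-C\,d_k(H,O_k). \tag{9}$$

Finally, $d_k(\mathrm{Hilb}\,\psi,\mathrm{Hilb}\,\phi)\to d(\psi,\phi)$ for $\psi,\phi\in\mathcal H$ [DLR]. Changing the smooth volume form in $\mathrm{Hilb}$ moves a point by only $O(1/k)$. By density of $\mathcal H$ and the triangle inequality:

* If $H_k\to u$ and $H_k'\to u'$, then $d_k(H_k,H_k')\to d(u,u')$.
* (*Approximation principle.*) If $H_k^j\to u_j$ for each $j$, $u_j\to u$, and $\lim_j\limsup_kd_k(H_k,H_k^j)=0$, then $H_k\to u$.

## 3. Classical solutions of the resolvent equation

**Proposition 1.** *For $\phi\in\mathcal H$ and $\lambda>0$ there is $\psi\in C^{4,1/2}$ with $\omega_\psi>0$ and*
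$$\lambda(\bar S-S(\psi))=v(\psi,\phi).$$

Approximate solutions of equations of this kind are constructed in [H, LW, Z]. The homotopy and the one-sided estimate below appear in that work; see [Z, §5]. We give a complete proof, in which Lemma 2 removes the need to smooth the right-hand side.

Replacing $\omega$ by $\omega_\phi$, assume $\phi=0$, and write $v_\psi=v(\psi,0)$.

**Lemma 2.** *On the set of $\psi\in\mathcal H$ with $\|\psi\|_{C^3}\le\Lambda$ and $\omega_\psi\ge\omega/\Lambda$,*
$$\|v_\psi-v_{\psi'}\|_\infty\le C_\Lambda\|\psi-\psi'\|_{C^2},\qquad\operatorname{Lip}(v_\psi)\le C_\Lambda.$$

*Proof.* By (1), $v_\psi$ is uniformly bounded. Let $w(z,s)=\gamma_s(z)-\psi(z)$. This is the largest $\omega_\psi$-subgeodesic with boundary values at most $0$ and $-\psi$, and it is uniformly Lipschitz in $z$.

For the first estimate, we have $\omega_{\psi'}\ge(1-\varepsilon)\omega_\psi$ with $\varepsilon=C\|\psi-\psi'\|_{C^2}$, and we may assume $\varepsilon<1$. Then $\psi'+(1-\varepsilon)w-C'\varepsilon s$ is a subgeodesic that starts at $\psi'$ and ends below $0$. Hence $v_{\psi'}\ge(1-\varepsilon)v_\psi-C'\varepsilon$. Now exchange $\psi$ and $\psi'$.

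For the second estimate, take nearby points $x,y$ in a chart from a fixed finite atlas, containing $\{|z-y|\le2\}$. Choose a uniform $c>0$ with $c\,dd^c|z|^2\le\omega_\psi/2$. Put $\tau=x-y$ and $\varepsilon=\kappa|\tau|<1$, with $\kappa$ a large constant. Define
$$w^1=(1-\varepsilon)w(z+\tau,s)-c\varepsilon|z-y|^2\quad(|z-y|\le1),\qquad w^2=(1-\varepsilon)w-c\varepsilon/2 .$$
The translate of $\omega_\psi$ by $\tau$ is at most $(1+C|\tau|)\omega_\psi$. So $w^1$ is a local $\omega_\psi$-subgeodesic if $\kappa$ is large. On $|z-y|=1$ we have $w^1-w^2\le C|\tau|-c\varepsilon/2<0$.

Thus $\max(w^1,w^2)$, extended by $w^2$, is a global $\omega_\psi$-subgeodesic. Its boundary values are at most $0$ and $-\psi+C\varepsilon$, so it is at most $w+C\varepsilon s$. At $z=y$ this gives
$$(1-\varepsilon)w(x,s)\le w(y,s)+C\varepsilon s .$$
Dividing by $s$ and letting $s\to0$ gives $v_\psi(x)\le v_\psi(y)+C|x-y|$. ∎

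We use Lemma 2 to extend $v_\psi$ by continuity to $C^4$ Kähler potentials. Lemma 2, (1) and (2) remain valid for them.

The next lemma is the $C^0$ argument of Chen and Cheng. We include it to show that a one-sided hypothesis suffices.

**Lemma 3.** *If $\psi\in\mathcal H$, $\mathrm{Ent}(\psi)\le\Lambda$ and $\Delta_\psi F\ge-\Lambda-\Lambda\operatorname{tr}_\psi\omega$, then $\operatorname{osc}\psi$ and $\sup F$ are at most $C_\Lambda$.*

*Proof.* Normalize $\sup\psi=0$. By Yau's theorem, solve $\omega_\zeta^n=b^{-1}(1+F^2)^{1/2}e^F\omega^n$ with $\sup\zeta=0$. The entropy bound gives $1\le b\le C$. By the uniform Skoda estimate, we can fix $\varepsilon\in(0,1)$ with $\int e^{-3\varepsilon\zeta}\omega^n\le C$.

Put $U=F+\varepsilon\zeta-(\Lambda+2)\psi$. Since $\operatorname{tr}_\psi\omega_\zeta\ge nb^{-1/n}(1+F^2)^{1/2n}$, there is a uniform $C_1$ with
$$\Delta_\psi U\ge\operatorname{tr}_\psi\omega-C_1\mathbf 1_{\{F\le C_1\}} .$$
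Take a unit coordinate ball centred at a maximum point of $U$, and a uniform $c>0$ with $c\,dd^c|z|^2\le\omega$. Apply the Alexandrov–Bakelman–Pucci estimate to $U-c|z|^2$ on the subset $\Omega=\{U-c|z|^2>\max U-c\}$ of this ball. It gives
$$c\le C\,\|e^{F/n}\mathbf 1_{\{F\le C_1\}}\|_{L^{2n}(\Omega)} .$$
So $\Omega\cap\{F\le C_1\}$ has volume bounded below. On this set, $-(\Lambda+2)\psi\ge\max U-c-C_1$. Since $\|\psi\|_{L^1}\le C$, it follows that $\max U\le C$.

Hence $F\le C-\varepsilon\zeta$, and the densities of $\omega_\psi^n$ and $\omega_\zeta^n$ are bounded in $L^2$. Kołodziej's estimate bounds $\psi$ and $\zeta$, and therefore $\sup F$. ∎

*Proof of Proposition 1.* Fix $A>0$ with $\chi=\operatorname{Ric}\omega+A\omega>0$. Let $\mathcal X=\{G\in C^{2,1/2}:\int G\,\omega^n=0\}$. For $G\in\mathcal X$, the Aubin–Yau theorem gives a unique Kähler potential $u\in C^{4,1/2}$ with
$$\omega_u^n=e^{Au+G}\omega^n.$$
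On bounded subsets of $\mathcal X$, $u$ is bounded in $C^{4,1/2}$ and $\omega_u$ is uniformly positive.

Put $\psi=u-E(u)$, and define $\mathcal K(G)\in\mathcal X$ by
$$\Delta_\psi\mathcal K(G)=\operatorname{tr}_\psi\chi-\bar\chi+v_\psi/\lambda. \tag{10}$$
The right side has mean zero by (1), because $E(\psi)=0$.

By Lemma 2 and Schauder estimates, $\mathcal K$ maps bounded sets to bounded subsets of $C^{2,3/4}$, so it is compact. It is also continuous. Indeed, if $G_j\to G$, then $u_j\to u$ uniformly by the maximum principle, hence in $C^4$. The data in (10) then converge uniformly, and compactness and uniqueness give $\mathcal K(G_j)\to\mathcal K(G)$.

We claim that the solutions of $G=\theta\mathcal K(G)$, $0\le\theta\le1$, are bounded in $\mathcal X$. Since $F-A\psi-G$ is constant and $\Delta_\psi F=\operatorname{tr}_\psi\operatorname{Ric}\omega-S(\psi)$, such a solution satisfies
$$\bar S-S(\psi)+(1-\theta)(\operatorname{tr}_\psi\chi-\bar\chi)=\theta v_\psi/\lambda. \tag{11}$$
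Apply (2) with the form $(1-\theta)\chi$ and $\phi=0$. This gives
$$\mathrm{Ent}(\psi)+(1-\theta)A\,\mathcal J_\omega(\psi)+\frac\theta\lambda d(\psi,0)^2\le\theta\,\mathcal J_{\operatorname{Ric}\omega}(\psi)\le C\theta\,(1+d(\psi,0)).$$
So $\mathrm{Ent}(\psi)\le C$. In addition, $\mathcal J_\omega(\psi)\le C$ if $\theta\le\frac12$, and $d(\psi,0)\le C$ if $\theta\ge\frac12$. In both cases $0\le\sup\psi\le C$, so $v_\psi\ge-C$ by (1).

Equation (11) has the form $\Delta_\psi F=\operatorname{tr}_\psi\eta-f$, with
$$\eta=\operatorname{Ric}\omega-(1-\theta)\chi,\qquad f=\bar S-(1-\theta)\bar\chi-\theta v_\psi/\lambda\le C .$$
Lemma 3 bounds $\|\psi\|_\infty$, and then (1) bounds $\|f\|_\infty$. The Chen–Cheng estimates now give $\|\psi\|_{C^3}\le C$ and $\omega_\psi\ge\omega/C$. Both results apply to our $C^4$ solution: approximate it in $C^4$ by smooth potentials, and define $f$ for these by the equation.

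Lemma 2 and Schauder estimates for (10) now bound $G$, which proves the claim. By Schaefer's theorem $\mathcal K$ has a fixed point, and it solves (11) with $\theta=1$. ∎

## 4. Resolvents and Mosco convergence

**Lemma 4.** *Let $\psi,\phi\in\mathcal H$ and $g\in C^\infty(X)$. Put $D=d(\psi,\phi)$ and $\varepsilon=\|g-v(\psi,\phi)\|_\infty$. Define $a_k$ by $\exp_{\mathrm{Hilb}\,\psi}a_k=\mathrm{Hilb}\,\phi$. Then*
$$\limsup_k|a_k-\mathrm{Op}(g)|^2\le4D\varepsilon+\varepsilon^2 .$$

*Proof.* For small $s\ge0$ let $c(s)=\mathrm{Hilb}(\psi+sg)$. With Toeplitz operators taken at $\psi+sg$, its velocity is $\mathrm{Op}(g_s)$, where $g_s=g-k^{-1}\Delta_{\psi+sg}\,g$. Its covariant acceleration is
$$-k^{-1}\big(c^{-1}\ddot c-(c^{-1}\dot c)^2\big)=\mathrm{Op}(\dot g_s)-k\big(\mathrm{Op}(g_s^2)-\mathrm{Op}(g_s)^2\big).$$
By (7), this is bounded independently of $k$ and $s$.

The function $\frac12d_k(\cdot,\mathrm{Hilb}\,\phi)^2$ is convex. Its gradient is bounded along $c$ and equals $-a_k$ at $c(0)$. Hence
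$$\tfrac12d_k(c(s),\mathrm{Hilb}\,\phi)^2\ge\tfrac12|a_k|^2-s\langle a_k,\mathrm{Op}(g_0)\rangle-Cs^2 .$$
Letting $k\to\infty$ gives
$$\liminf_k\langle a_k,\mathrm{Op}(g)\rangle\ge\frac{D^2-d(\psi+sg,\phi)^2}{2s}-Cs .$$
On the other hand,
$$d(\psi+sg,\phi)\le d(\gamma_s,\phi)+\|\psi+sg-\gamma_s\|_\infty\le(1-s)D+s\varepsilon+o(s).$$
So the liminf is at least $D(D-\varepsilon)$. Since $|a_k|\to D$ and $\lim|\mathrm{Op}(g)|\le D+\varepsilon$, expanding the square proves the lemma. ∎

**Proposition 5.** *If $H_k\to u$, then $J_\lambda^kH_k\to J_\lambda u$. If $\phi\in\mathcal H$, then also $Z_k(J_\lambda^k\mathrm{Hilb}\,\phi)\to M(J_\lambda\phi)$.*

*Proof.* By nonexpansiveness and the approximation principle, it suffices to treat $H_k=\mathrm{Hilb}\,\phi$. Put
$$\Phi_k=Z_k+\frac{d_k(\cdot,H_k)^2}{2\lambda},\qquad\Phi=M+\frac{d(\cdot,\phi)^2}{2\lambda}.$$
Take $\psi$ from Proposition 1, and $\psi_j\in\mathcal H$ converging to $\psi$ in $C^4$. Then $\Phi(\psi_j)\to\Phi(\psi)$. Put $P_k^j=\mathrm{Hilb}\,\psi_j$ and $\varepsilon_{k,j}=|\nabla\Phi_k(P_k^j)|$.

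By Lemma 2, $\|\lambda(\bar S-S(\psi_j))-v(\psi_j,\phi)\|_\infty\to0$. So (8) and Lemma 4, applied with $g=\lambda(\bar S-S(\psi_j))$, give
$$\lim_j\limsup_k\varepsilon_{k,j}=0 .$$
By strong convexity, every $H\in\mathcal B_k$ satisfies
$$\Phi_k(H)\ge\Phi_k(P_k^j)-\varepsilon_{k,j}\,d_k(H,P_k^j)+\frac{d_k(H,P_k^j)^2}{2\lambda}. \tag{12}$$

First take $H=\mathrm{Hilb}\,w$ with $w\in\mathcal H$. Letting $k\to\infty$ and then $j\to\infty$ gives $\Phi(w)\ge\Phi(\psi)$. By density in energy, $\psi=J_\lambda\phi$.

Next take $H=J_\lambda^kH_k$, the minimizer of $\Phi_k$. Then (12) gives
$$d_k(H,P_k^j)\le2\lambda\varepsilon_{k,j},\qquad0\le\Phi_k(P_k^j)-\Phi_k(H)\le\lambda\varepsilon_{k,j}^2/2 .$$
So $J_\lambda^kH_k\to\psi$ and $\min\Phi_k\to\Phi(\psi)$. Both assertions follow. ∎

*Proof of Theorem C.* Part 2 follows from (9), density in energy and a diagonal argument.

For part 1, let $H_k\to u$ weakly and choose $P_k\to u$. Take $\phi\in\mathcal H$ with $d(\phi,u)\le1$, and put $Q_k=J_\lambda^k\mathrm{Hilb}\,\phi$. By (3),
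$$Z_k(H_k)\ge Z_k(Q_k)+\frac{d_k(Q_k,H_k)^2-d_k(\mathrm{Hilb}\,\phi,H_k)^2}{2\lambda}.$$
The projection of $H_k$ onto $[P_k,Q_k]$ lies at distance $o(1)$ from $P_k$. Hence $d_k(Q_k,H_k)\ge d_k(P_k,H_k)-o(1)$, and Proposition 5 gives
$$\liminf Z_k(H_k)\ge M(J_\lambda\phi)-C\,d(u,\phi)/\lambda,$$
with $C$ independent of $\phi$. Let $\phi\to u$ and then $\lambda\to0$, using lower semicontinuity of $M$. ∎

*Proof of Corollary D.* Rescale $B_k$ so that $-C\le\mathrm{FS}\,B_k\le0$. The upper bound gives $|s|^2_{h^k}\le N\,B_k(s,s)$, hence $O_k\le NB_k$. The lower bound, the equation $B_k=TB_k$ and (6) give
$$B_k(s,s)\le e^{Ck}\sup|s|_{h^k}^2\le2Ne^{Ck}O_k(s,s).$$
So $d_k(B_k,O_k)\le C'$. Since $J_\lambda^kB_k=B_k$, we get $d_k(J_\lambda^kO_k,O_k)\le2C'$. By Proposition 5, $d(J_\lambda0,0)\le2C'$ for all $\lambda$.

By Jost's theorem (stated in [Ba, §1]), resolvents that stay bounded as $\lambda\to\infty$ converge to a minimizer. By density in energy, this point also minimizes $M$ on $\mathcal E^1$. Such minimizers are smooth and have constant scalar curvature [CC]. ∎

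## 5. Potentials and the balancing flow

The next lemma passes from convergence in $\mathcal B_k$ to convergence of potentials.

**Lemma 6.**

1. *A sequence $H_k\to u$ quantizes $u$ if and only if $Z_k(H_k)=o(k)$.*
2. *There is $C$ such that, for large $k$, $Z_k(H)\le k$ implies $H\ge e^{-kC(1+d_k(H,O_k))}O_k$.*

*Proof.* Fix $\psi\in\mathcal H$ and let $Q=\mathrm{Hilb}\,\psi$. By (8), $\mu_Q\le2$ for large $k$. Write $H=\exp_Qa$, $u_0=\mathrm{FS}\,Q$, $u_1=\mathrm{FS}\,H$ and $v=v(u_0,u_1)$.

The path $\mathrm{FS}(\exp_Qsa)$ is a subgeodesic from $u_0$ to $u_1$, so $v\ge\sum a_ip_i$. By Jensen's inequality,
$$\int v_-^2\,\mathrm{MA}(u_0)\le\frac1N\sum a_i^2(\mu_Q)_{ii}\le2|a|^2 .$$
By (1) and the definition of $Z_k$,
$$\int v\,\mathrm{MA}(u_0)=\frac{\operatorname{tr}a}N+\frac{Z_k(H)-Z_k(Q)}{2k}. \tag{13}$$
Using $|v|=v+2v_-$ and $v\le u_1-u_0$, we obtain
$$d_1(u_0,u_1)\le4d_k(H,Q)+\frac{Z_k(H)-Z_k(Q)}{2k}, \tag{14}$$
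$$d(u_0,u_1)^2\le2d_k(H,Q)^2+d_1(u_0,u_1)\,\sup(u_1-u_0)_+ . \tag{15}$$
Note that $u_0\to\psi$ uniformly, by (6).

If $(H_k)$ quantizes $u$, then (13) gives $\limsup|Z_k(H_k)|/2k\le2d(u,\psi)$ for every $\psi$. So $Z_k(H_k)=o(k)$.

Conversely, suppose $H_k\to u$ and $Z_k(H_k)=o(k)$. Letting $\psi\to u$ in (14) shows that $\mathrm{FS}\,H_k\to u$ in $d_1$, hence in $L^1$. If $\psi\ge u$, Hartogs' lemma gives $\sup(\mathrm{FS}\,H_k-\psi)_+\to0$. Then (15) gives $\limsup d(\mathrm{FS}\,H_k,\psi)\le\sqrt2\,d(u,\psi)$. Letting $\psi$ decrease to $u$ proves part 1.

For part 2, take $\psi=0$ in (14). It gives $\sup\mathrm{FS}\,H\le R:=C(1+d_k(H,O_k))$. So $|s|^2_{h^k}\le Ne^{kR}H(s,s)$, and integration gives $O_k\le Ne^{kR}H$. ∎

*Proof of Theorem A for the balancing flow.* This is Bačák's argument [Ba, §4]. Take $\phi\in\mathcal H$ and $Q_k=\mathrm{Hilb}\,\phi$. The slopes $|\nabla Z_k(Q_k)|$ are bounded by (8), and $|\partial M|(\phi)<\infty$. By (5),
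$$d_k\big(\mathsf C^k_{t_k}Q_k,(J^k_{t/m})^mQ_k\big)\le C\Big(\frac tm+|t_k-t|\Big),\qquad d\big(\mathsf C_t\phi,(J_{t/m})^m\phi\big)\le\frac{Ct}m .$$
For fixed $m$, Proposition 5 gives $(J^k_{t/m})^mQ_k\to(J_{t/m})^m\phi$. The approximation principle then gives $\mathsf C^k_{t_k}Q_k\to\mathsf C_t\phi$.

Letting $\phi\to u$ and using nonexpansiveness, we get $\mathsf C^k_{t_k}H_k\to\mathsf C_tu$. Finally, $-C\le Z_k(\mathsf C^k_{t_k}H_k)\le Z_k(H_k)=o(k)$, so Lemma 6 applies. ∎

## 6. The iteration for all time

**Lemma 7.** *We have $Z_k(TH)\le Z_k(H)$. If $R\ge0$ and both $H$ and $TH$ are at least $e^{-kR}Q$, then*
$$d_k(TH,Q)^2-d_k(H,Q)^2\le2\delta_k\big(Z_k(Q)-Z_k(TH)\big)+\frac Rk\big(Z_k(H)-Z_k(TH)\big).$$

*Proof.* The monotonicity is Donaldson's [D1]; we need a quantitative form. With $u=\mathrm{FS}\,H$, concavity of $E$ and Jensen's inequality give
$$E(\mathrm{FS}\,TH)-E(u)\le\frac1k\int\log\rho_k(u)\,\mathrm{MA}(u)\le0 .$$
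Since $\operatorname{tr}\mu=N$, it follows that
$$Z_k(H)-Z_k(TH)\ge-\frac2N\log\det\mu\ge0. \tag{16}$$

Consider the function
$$\beta(x)=(\log x)^2+2(kR+1)\log x.$$
Since $\beta''(x)=-2(\log x+kR)/x^2$, it is concave on $[e^{-kR},\infty)$. Hence $Y\mapsto\operatorname{tr}\beta(Y)$ is concave on Hermitian matrices $Y\ge e^{-kR}$.

Choose a $Q$-orthonormal basis in which $H$ has matrix $Y_0=\operatorname{diag}(x_i)$. Let $Y_1$ be the matrix of $TH$, so that $(Y_1)_{ii}=x_i\mu_{ii}$. We have $Q=\exp_Ha$ with $a=\operatorname{diag}(k^{-1}\log x_i)$. Using concavity, then $\operatorname{tr}\mu=N$, then convexity of $Z_k$, we get
$$\begin{aligned}\operatorname{tr}\beta(Y_1)-\operatorname{tr}\beta(Y_0)&\le2\sum_i(\log x_i+kR+1)(\mu_{ii}-1)\\&=N\langle a,\nabla Z_k(H)\rangle\le N\big(Z_k(Q)-Z_k(H)\big).\end{aligned}$$
The left side equals
$$k^2N\big(d_k(TH,Q)^2-d_k(H,Q)^2\big)+2(kR+1)\log\det\mu .$$
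Divide by $k^2N$ and apply (16). ∎

*Proof of Theorem A for the iteration.* Write $H^m=T^mH_k$ for $0\le m\le m_k$. Suppose all these iterates are at least $e^{-kR}Q$. Summing Lemma 7 and using monotonicity gives, for $l\le m\le m_k$,
$$d_k(H^m,Q)^2-d_k(H^l,Q)^2\le2(m-l)\delta_k\big(Z_k(Q)-Z_k(H^m)\big)+\frac Rk\big(Z_k(H^l)-Z_k(H^m)\big). \tag{17}$$

*Step 1: a priori bounds.* Let $D_k=\max_{m\le m_k}d_k(H^m,O_k)$. For large $k$ we have $Z_k(H^m)\le Z_k(H_k)\le k$. By Lemma 6, (17) holds with $Q=O_k$ and $R=C(1+D_k)$. Taking $l=0$ and using (9),
$$D_k^2\le C+CD_k+\frac{C(1+D_k)}k(k+CD_k).$$
Hence $D_k$ is bounded.

Now fix $\psi\in\mathcal H$ and let $Q=\mathrm{Hilb}\,\psi$. Since $O_k\ge e^{-kC_\psi}Q$, (17) holds with $R$ independent of $k$. Also $-C\le Z_k(H^m)\le o(k)$. So, uniformly in $l\le m\le m_k$,
$$d_k(H^m,Q)^2-d_k(H^l,Q)^2\le2(m-l)\delta_k\big(Z_k(Q)-Z_k(H^m)\big)+o(1). \tag{18}$$

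*Step 2: comparison with the flow.* We adapt the usual uniqueness proof for evolution variational inequalities. Fix $\phi\in\mathcal H$ and an integer $p\ge1$. For $0\le i\le p$, put
$$l_i=\lfloor im_k/p\rfloor,\qquad Y_i=H^{l_i},\qquad W_i=\mathsf C^k_{l_i\delta_k}\mathrm{Hilb}\,\phi,\qquad w_i=\mathsf C_{it/p}\,\phi.$$
By §5, $W_i\to w_i$. Also $\tau_i:=(l_{i+1}-l_i)\delta_k\to t/p$. Let $e_i=\limsup_kd_k(Y_i,W_i)^2$.

Take $\psi\in\mathcal H$ with $d(\psi,w_i)\le1$, and let $Q=\mathrm{Hilb}\,\psi$. By (18) and (4),
$$d_k(Y_{i+1},Q)^2-d_k(Y_i,Q)^2\le2\tau_i\big(Z_k(Q)-Z_k(Y_{i+1})\big)+o(1),$$
$$d_k(Y_{i+1},W_{i+1})^2-d_k(Y_{i+1},W_i)^2\le2\tau_i\big(Z_k(Y_{i+1})-Z_k(W_{i+1})\big).$$
When we add these, $Z_k(Y_{i+1})$ cancels. Replacing $Q$ by $W_i$ in the squared distances costs at most $C\,d_k(Q,W_i)$, with $C$ independent of $\psi$. Theorem C and (9) now give
$$e_{i+1}\le e_i+\frac{2t}p\big(M(\psi)-M(w_{i+1})\big)+C\,d(\psi,w_i).$$
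Let $\psi\to w_i$ with $M(\psi)\to M(w_i)$, and sum over $i$. The result is
$$\limsup_kd_k\big(H^{m_k},\mathsf C^k_{m_k\delta_k}\mathrm{Hilb}\,\phi\big)^2\le d(u,\phi)^2+\frac{2t}p\big(M(\phi)-M(\mathsf C_t\phi)\big).$$
Let $p\to\infty$ and then $\phi\to u$. The approximation principle gives $H^{m_k}\to\mathsf C_tu$. Since $Z_k(H^{m_k})=o(k)$, Lemma 6 shows that $(H^{m_k})$ quantizes $\mathsf C_tu$.

Local uniformity follows because the sequence $m_k$ was arbitrary and $t\mapsto\mathsf C_tu$ is continuous. ∎

## 7. Smooth convergence

We use approximate solutions of high order, as in [D1, F, T]. Because there are of order $k^2$ steps, we need the Lipschitz constant of $T$ to be $1+O(k^{-2})$, although $\mu-1$ is only $O(k^{-1})$. The next lemma provides this.

**Lemma 8.** *If $\varepsilon=\|\mu_H-1\|\le\frac12$, then $dT_H$ has norm at most $1+C\varepsilon^2$, with $C$ an absolute constant.*

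*Proof.* Let $u=\mathrm{FS}\,H$. Define a symmetric operator $\mathcal P\ge0$ on the tangent space at $H$ by
$$\langle\mathcal Pa,b\rangle=\int f_b\,(f_a-k^{-1}\Delta_uf_a)\,\mathrm{MA}(u).$$
The formulas for $d\mathrm{FS}$ and $d\mathrm{Hilb}$ give $dT_H(a)=\mu^{-1}\mathcal Pa$. Its norm at $TH$ is $|\mu^{-1/2}(\mathcal Pa)\mu^{-1/2}|$.

Put $\mathcal Qa=\frac12(\mu a+a\mu)-\mathcal Pa$. Then
$$\frac{d^2}{ds^2}\Big|_{0}E(\mathrm{FS}\exp_Hsa)=\int\big(k(f_{a^2}-f_a^2)+f_a\Delta_uf_a\big)\mathrm{MA}(u)=k\langle\mathcal Qa,a\rangle .$$
Convexity of $Z_k$ gives $\mathcal Q\ge0$, and $\mathcal P\ge0$ gives $\mathcal Q\le\frac32$. Let $|a|=1$ and $y=|\mathcal Qa|$. Then $\langle\mathcal Qa,a\rangle\ge\frac23y^2$, so
$$|a-\mathcal Qa|\le(1-y^2/3)^{1/2}\le1-y^2/6 .$$

In an eigenbasis of $\mu$, the matrix $\frac12\mu^{-1/2}(\mu a+a\mu)\mu^{-1/2}$ has entries
$$a_{ij}\,\frac{\mu_i+\mu_j}{2\sqrt{\mu_i\mu_j}}=a_{ij}\big(1+O(\varepsilon^2)\big).$$
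Also $|\mu^{-1/2}(\mathcal Qa)\mu^{-1/2}-\mathcal Qa|\le C\varepsilon y$. Therefore
$$|dT_H(a)|\le1-y^2/6+C\varepsilon y+C\varepsilon^2\le1+C'\varepsilon^2 .\qquad∎$$

*Proof of Theorem B.* We may assume $r\ge2$. Put $q=n+r+2$.

*Step 1: consistency.* By (6),
$$\mathrm{FS}\,\mathrm{Hilb}\,\psi\sim\psi+\delta_k\Big(S(\psi)-\bar S+\sum_{j\ge1}k^{-j}b_j(\psi)\Big)$$
for smooth differential operators $b_j$. Put $\psi_t=\phi_t+\sum_{j=1}^qk^{-j}\xi_j(t)$, and expand $\delta_k^{-1}(\psi_{t+\delta_k}-\mathrm{FS}\,\mathrm{Hilb}\,\psi_t)$ in powers of $1/k$.

The constant term vanishes because $\phi_t$ is a Calabi flow. For $1\le j\le q$, the coefficient of $k^{-j}$ is $\partial_t\xi_j-dS_{\phi_t}(\xi_j)$ plus a smooth function determined by $\phi,\xi_1,\dots,\xi_{j-1}$. The leading part of $dS_{\phi_t}$ is $-\Delta_{\phi_t}^2$. So we can make these coefficients vanish by solving linear parabolic equations successively on $[0,t_0]$, with $\xi_j(0)=0$. Then
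$$\|\psi_{t+\delta_k}-\mathrm{FS}\,\mathrm{Hilb}\,\psi_t\|_{C^2}\le Ck^{-q-3}.$$
With $P_m=\mathrm{Hilb}\,\psi_{m\delta_k}$, we have $P_0=\mathrm{Hilb}\,\phi_0$ and
$$d_k(TP_m,P_{m+1})\le Ck^{-q-3}. \tag{19}$$

*Step 2: stability.* Let $H=\exp_{P_m}a$ with $|a|\le k^{-q}$. With the $p_i$ taken at $P_m$,
$$\mathrm{FS}\,H-\mathrm{FS}\,P_m=\frac1k\log\Big(1+\sum_i(e^{ka_i}-1)p_i\Big).$$
Since $0\le p_i\le1$, (6) and Cauchy estimates on balls of radius $1/k$ give $\|p_i\|_{C^r}\le Ck^r$. Also $\sum|a_i|\le N|a|\le Ck^{n-q}$. Hence
$$\|\mathrm{FS}\,H-\mathrm{FS}\,P_m\|_{C^r}\le Ck^{-2}. \tag{20}$$
It follows that $H$, $P_m$, $TP_m$ and $TH$ all agree up to factors $1+O(1/k)$. So $\|\mu_H-1\|\le C/k$. By Lemma 8, $T$ is $(1+Ck^{-2})$-Lipschitz on the convex ball of radius $k^{-q}$ about $P_m$.

*Step 3: conclusion.* Let $e_m=d_k(T^mP_0,P_m)$, so $e_0=0$. As long as $e_m\le k^{-q}$, Step 2 and (19) give
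$$e_{m+1}\le(1+Ck^{-2})e_m+Ck^{-q-3}.$$
By induction, $e_m\le C'k^{-q-1}\le k^{-q}$ for all $m\le2k^2t_0$, once $k$ is large. So (20) applies to $H=T^mP_0$. Since $\|\mathrm{FS}\,P_m-\phi_{m\delta_k}\|_{C^r}\le C/k$, the theorem follows. ∎
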